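# Uniqueness and nondegeneracy of ground states for mixed-dispersion Schrödinger equations of every order

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that $\prod_{j=1}^m(-\Delta+\mu_j)u=u^p$ has exactly one positive finite-energy solution in $\mathbb R^N$ up to translation, and that this solution is nondegenerate. This holds for all $N$, all $m$, all $\mu_j>0$ and all subcritical $p>1$. The case $m=2$ answers a question of Bonheure, Casteras, dos Santos and Nascimento.

## 1. Introduction

Standing waves of the fourth-order Schrödinger equation with mixed dispersion solve
$$\gamma\Delta^2u-\beta\Delta u+\alpha u=|u|^{p-1}u\quad\text{in }\mathbb R^N,\qquad \alpha,\gamma>0. \tag{1}$$
For $\beta\ge2\sqrt{\alpha\gamma}$ and subcritical $p$, Bonheure and Nascimento [4] proved that ground states exist, have one sign and are radial. Bonheure, Casteras, dos Santos and Nascimento [3, end of §1] left open whether they are unique and nondegenerate.

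The condition $\beta\ge 2\sqrt{\alpha\gamma}$ says exactly that the operator in (1) is $\gamma(-\Delta+\mu_1)(-\Delta+\mu_2)$ with $\mu_1,\mu_2>0$. We answer the question for any number of factors.

**Theorem 1.** *Let $N,m\ge1$, let $\mu_1,\dots,\mu_m>0$, and put $L=\prod_j(-\Delta+\mu_j)$. Let $p>1$, with $p<\frac{N+2m}{N-2m}$ if $N>2m$.*

1. *The equation $Lu=u^p$ has exactly one positive solution $U\in H^m(\mathbb R^N)$ up to translation.*
2. *The operator $L-pU^{p-1}$ has Morse index one, and its kernel is spanned by $\partial_1U,\dots,\partial_NU$.*
3. *The minimizers of $\langle Lu,u\rangle/\|u\|_{p+1}^2$ are the nonzero multiples of the translates of $U$.*

*In particular, for $\beta\ge2\sqrt{\alpha\gamma}$ the ground state of (1) is nondegenerate and unique up to sign and translation.*

We deduce this from a result on the cyclic system
$$-\Delta u_j+\mu_ju_j=u_{j+1}^{p_j},\qquad u_j>0\ \text{in }\mathbb R^N,\qquad u_j\to0\ \text{at infinity}\qquad (j\in\mathbb Z/m\mathbb Z). \tag{2}$$

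**Theorem 2.** *Let $\mu_j>0$, $p_j\ge1$ and $\Pi:=\prod_jp_j>1$. Assume that $\mu_j=\min_i\mu_i$ whenever $p_j>1$. Then (2) has at most one classical solution up to translation. At such a solution, every classical solution of*
$$-\Delta\varphi_j+\mu_j\varphi_j=p_ju_{j+1}^{p_j-1}\varphi_{j+1},\qquad \varphi_j\to0\ \text{at infinity}, \tag{3}$$
*has the form $\varphi_j=e\cdot\nabla u_j$ for a single vector $e\in\mathbb R^N$.*

### Previous results

- For $m=1$, Theorem 1 is Kwong's theorem [11]; see also Weinstein [15].
- For $m=2$ and $N=1$, uniqueness and nondegeneracy are in [3], building on [1, 5].
- For $m\ge2$ and $N\ge2$, the results I know are perturbative. They require small higher-order terms and an $H^1$-subcritical power [3, 4, 7].
- For the system $-\Delta u+u=v^p$, $-\Delta v+v=u^q$ with $p,q>1$, uniqueness and nondegeneracy are quoted and used in the recent paper [9]. Theorem 2 contains this case, and I claim no novelty for it. It does not cover (1), where one exponent equals $1$ and the masses may differ.

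To my knowledge, Theorem 1 is new for all $N\ge2$ and $m\ge2$ outside the perturbative regime. Some condition on $\beta$ is necessary in (1), since ground states can be nonradial when $\beta$ is near $-2\sqrt{\alpha\gamma}$ [12].

### Method

We start from the approach of Maia, Nornberg and Pacella [14] to Lane–Emden systems, which has roots in [2, 8]. They use logarithmic derivatives to turn the radial problem into a quadratic system. They obtain uniqueness by comparing one solution with a dilate of another through the maximum principle.

The masses in (2) destroy the dilation invariance. However, if the quotients $u_{j+1}^{p_j}/u_j$ are nonincreasing, then the dilates are strict sub- and supersolutions *for the ordering of logarithmic derivatives*. One solution with this property is enough to exclude all others. We construct one by monotone iteration in an invariant cone, which is the main new ingredient (§4).

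Lemma 4 below is a form of the classical total positivity of Sturm–Liouville Green functions [10]. Total positivity and a monotone effective potential are also combined, in a spectral argument for the Choquard equation, in [16].

**Normalization.** Since $\Pi\neq1$, a dilation and multiplication of the $u_j$ by constants reduce Theorem 2 to the case $\min_j\mu_j=1$. We also relabel cyclically so that $p_m>1$. These conventions hold in §§2–6.

## 2. Comparison of logarithmic derivatives

Points of $\mathbb R^N$ are denoted by $\xi$. Put $r=|\xi|$ and $n=N-1$. Let $G_\nu=(-\Delta+\nu)^{-1}$, acting on bounded functions. It is convolution with a positive, radial, exponentially decaying kernel of integral $1/\nu$.

For a positive radial function $f$, put
$$x_f=-f'/f .$$
Write $f\preceq\tilde f$ if $x_f\le x_{\tilde f}$, that is, if $\tilde f/f$ is nonincreasing. Let $\mathcal P$ be the set of smooth positive radial functions with
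$$c\min(r,1)\le x_f\le C\min(r,1)\quad\text{for some }c,C>0.$$

Call a smooth radial function *tame* if it and its gradient decay exponentially and its Laplacian is bounded. If $f\in\mathcal P$, then $g=G_\nu f$ is tame and $|\nabla g|\le G_\nu|\nabla f|\le Cg$.

Let $K$ be the decaying radial solution of $\Delta K=K$ on $r>0$:
$$K=e^{-r}\quad(N=1),\qquad K=\int_1^\infty e^{-rs}(s^2-1)^{(N-3)/2}\,ds\quad(N\ge2).$$
Then $k=-K'/K$ satisfies
$$k'=k^2-\frac nrk-1. \tag{4}$$
For $N=1$ we have $k\equiv1$. For $N\ge2$, $k$ is the mean and $-k'$ is the variance of $s$ under the normalized integrand. Hence $k>1$, $k'<0$ and $k(\infty)=1$.

**Lemma 3.** *(a) If $g=G_1F$ with $F$ smooth, bounded, positive and radial, then $x_g<k$.*

*(b) If $N\ge2$, then $1/k$ is concave and $0<-rk'/k\le1$.*

*Proof.* (a) The function $r^nKg\,(k-x_g)$ has derivative $-r^nKF<0$ and tends to $0$ at infinity.

(b) The function $\psi=1/k$ is bounded, $\psi'>0$, and $\psi'=-1+n\psi/r+\psi^2$. Differentiating twice gives
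$$\psi'''=\Big(\frac{n-2}r+2\psi\Big)\psi''+\frac{4\psi\psi'}r+2\psi'^2 .$$
If $\psi''\ge0$ at some point, then $\psi''>0$ afterwards, so $\psi$ is unbounded. Hence $\psi''<0$. Concavity and positivity give $r\psi'\le\psi$. ∎

**Lemma 4.** *Let $g,\tilde g$ be tame, with $f=(-\Delta+\nu)g>0$ and $\tilde f=(-\Delta+\nu)\tilde g$. Put $\phi=\tilde g/g$ and $\psi=\tilde f/f$.*

*(a) If $\psi'\ge0$ wherever $\phi'<0$, then $\phi'\ge0$ everywhere.*

*(b) If $\psi$ is nondecreasing and nonconstant, then $\phi'>0$ on $(0,\infty)$ and $\phi''(0)>0$.*

*Proof.* The function $W=r^ng^2\phi'$ vanishes at $0$ and at $\infty$, and
$$W'=r^nfg\,(\phi-\psi).$$
On a component of $\{W<0\}$, the derivative $W'$ must be negative somewhere and positive later. But $\phi-\psi$ is decreasing on that component. This proves (a).

For (b), note that
$$-\Big(\frac{W'}{r^nfg}\Big)'+\frac W{r^ng^2}=\psi'\ge0,\qquad\psi'\not\equiv0 .$$
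So $W>0$ by the strong maximum principle. Also $\phi(0)=G_\nu(\psi f)(0)/G_\nu f(0)>\psi(0)$, and $Ng(0)\phi''(0)=f(0)(\phi(0)-\psi(0))$. ∎

Replacing $\tilde g$ by $-\tilde g$ gives the version for nonincreasing quotients. In particular, $G_\nu$ preserves $\preceq$ on $\mathcal P$.

For $R\ge1$ put $s=\sqrt{R^2+r^2}$ and $E_a=e^{-as}$. Then $x_{E_a}=ar/s$ and
$$\frac{(-\Delta+\nu)E_a}{E_a}=q_a(s):=\nu-a^2+\frac{na}s+\frac{a^2R^2}{s^2}+\frac{aR^2}{s^3}. \tag{5}$$

**Lemma 5.** *Let $\nu\ge1$ and $0<b<\min(a,1)$. If $R\ge R_0(a,b,N)$, $f\in\mathcal P$ and $E_a\preceq f$, then $E_b\preceq G_\nu f$. In particular $G_\nu\mathcal P\subset\mathcal P$.*

*Proof.* We have $q_b\ge1-b^2$ and $|dq_b/ds|\le(n+5)/R$. So for large $R$ the quotient
$$\frac{(-\Delta+\nu)E_b}{f}=q_b\,e^{(a-b)s}\cdot\frac{E_a}f$$
is nondecreasing, and Lemma 4 applies. For the last assertion, note that each $f\in\mathcal P$ satisfies $E_c\preceq f$ for some $c>0$ and all $R\ge1$. ∎

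## 3. Basic properties of solutions

Let $(u_j)$ solve (2). It is smooth by elliptic regularity. The coefficients $A_j=p_ju_{j+1}^{p_j-1}$ are bounded, and $A_m\to0$ at infinity. Given $a\in[0,1)$, set $c_m=1$, choose $c_{m-1},\dots,c_1$ successively large, and then choose $\rho$ large, so that
$$A_jc_{j+1}<(\mu_j-a^2)c_j\qquad\text{for }|\xi|\ge\rho\text{ and all }j. \tag{6}$$
Evaluation at a minimum point gives the following principle.

**(MP)** *If $(-\Delta+\mu_j)w_j\ge A_jw_{j+1}$ for all $j$ in an open set, then $\min_jw_j/c_j$ has no negative interior minimum with $|\xi|\ge\rho$.*

This remains true if a nonnegative potential is added to $\mu_j$.

**Lemma 6.** *After a translation, every $u_j$ belongs to $\mathcal P$, and $x_{u_j}(r)\to1$ as $r\to\infty$.*

*Proof. Symmetry.* We use moving planes as in [6]. On $\{\xi_1>\lambda\}$ let $w_j^\lambda=u_j(2\lambda-\xi_1,\xi')-u_j(\xi)$. By convexity of the powers, (MP) applies to $w^\lambda$. So $w^\lambda\ge0$ for $\lambda\ge\rho$. Let $\lambda_0$ be the least number such that $w^\lambda\ge0$ for all $\lambda\ge\lambda_0$. It is finite because $u_j\to0$.

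Suppose $w^{\lambda_0}\not\equiv0$. The cyclic coupling, the strong maximum principle and Hopf's lemma show that all its components are positive, with positive inward derivative on the plane. For $\lambda$ near $\lambda_0$ we then have $w^\lambda\ge0$ where $|\xi|\le\rho$, and hence everywhere by (MP). This contradicts the choice of $\lambda_0$.

Thus $w^{\lambda_0}\equiv0$, and Hopf's lemma gives $\partial_1u_j<0$ for $\xi_1>\lambda_0$. This holds in every direction. So the $u_j$ are radial about a common point, and $u_j'<0$.

*The quadratic system.* The functions $x_j=x_{u_j}>0$ and $P_j=u_{j+1}^{p_j}/u_j$ satisfy
$$x_j'=x_j^2-\frac nrx_j-\mu_j+P_j,\qquad P_j'=P_j(x_j-p_jx_{j+1}). \tag{7}$$
We have $u_j=G_{\mu_j}u_{j+1}^{p_j}$, and $p_j=1$ whenever $\mu_j>1$. Since the resolvents commute, each $u_j$ equals $G_1F_j$ for some bounded $F_j>0$. Therefore $x_j<k$.

Since $u_{j+1}$ decreases, $1/P_j(r)$ is, for $r\ge1$, at least the integral of the kernel of $G_{\mu_j}$ over the ball $B_1(e_1)$. So $P_j$ is bounded. The same monotonicity gives $P_j(0)>\mu_j$, so $x_j'(0)>0$.

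Suppose $x_j(r_i)\to0$ for some $j$ and some sequence $r_i\to\infty$. A subsequence of the translates by $r_i$ converges to a nonnegative solution on $\mathbb R$ of (7) without the term $nx_j/r$. Because $\prod_lP_l=\prod_lu_{l+1}^{p_l-1}\to0$, the limit satisfies $\prod_lP_l\equiv0$. It also satisfies $x_j(0)=0$ and
$$-x_j''+2x_jx_j'+P_jx_j\ge0 .$$
Hence $x_j\equiv0$, $P_j\equiv\mu_j$ and $x_{j+1}\equiv0$. Going around the cycle gives $\prod_l P_l=\prod_l\mu_l$, a contradiction.

So $\ell_j:=\liminf_{r\to\infty}x_j>0$, and $u_j\in\mathcal P$. If $a<p_j\ell_{j+1}$, then $E_a\preceq u_{j+1}^{p_j}$ for all large $R$. Lemma 5 gives $\ell_j\ge\min(p_j\ell_{j+1},1)$. Iterating gives $\ell_j\ge\min(\Pi\ell_j,1)$, so $\ell_j\ge1$. Since $x_j<k$, we conclude that $x_j\to1$. ∎

## 4. An invariant cone

Define the linear operator
$$Mz=-z''+\Big(2k-\frac nr\Big)z'+\frac n{r^2}z .$$
Differentiating (4) gives $Mk=0$. With $\omega=r^nK'^2$, it follows that
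$$M(k\phi)=-\frac k\omega(\omega\phi')'.$$
Put $t=\int_1^r\omega^{-1}$, which tends to $\infty$ with $r$. Then **$Mz\ge0$ means that $z/k$ is a concave function of $t$**. In particular, if $z>0$ and $Mz\ge0$ on $(0,\infty)$, then $z/k$ is nondecreasing.

For $u\in\mathcal P$ let $V_u=(-\Delta+1)u/u=1+x_u'+nx_u/r-x_u^2$. Then
$$-V_u'=Mx_u-2(k-x_u)x_u'. \tag{8}$$
The cone is
$$\mathcal C=\{u\in\mathcal P:\ V_u>0,\quad V_u'\le0,\quad Mx_u\ge0\}.$$

**Proposition 7.** *Let $u\in\mathcal C$ and $p,\nu\ge1$, with $p=1$ or $\nu=1$. Then $g=G_\nu(u^p)$ belongs to $\mathcal C$, and $u^p/g$ is nonincreasing.*

Fix $\nu\ge1$. For a function $z(r)$, put
$$Q_z=\nu+z'+\frac nrz-z^2,\qquad \hat z=z-\frac{Q_z'}{Q_z}\quad\text{where }Q_z>0 .$$
If $g=G_\nu f$ and $z=x_g$, then $Q_z=f/g$ and $\hat z=x_f$. In general,
$$Mz=-Q_z'+2(k-z)z'=Q_z(\hat z-z)+2(k-z)z'. \tag{9}$$
We will compare $x_g/k$ with its tangent lines in the variable $t$. This requires the following computation.

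**Lemma 8.** *Let $N\ge2$. Suppose that on an interval*
$$Mz=0,\qquad 0<z<k,\qquad z'<0,\qquad (z/k)'\ge0 .$$
*Then on that interval $Q_z>0$, $\ 0<\hat z-z\le-2z'/z\le2/r$, and $M\hat z\le0$.*

*Proof.* Put $d=k-z$ and $S=-2dz'>0$. By (9), $Q_z'=-S$. Introduce
$$\kappa=rk,\quad Z=rz,\quad D=rd,\quad \Theta=-\frac{rk'}k,\quad\theta=-\frac{rz'}z,\quad\delta=-\frac{rd'}d,\quad\chi=-\frac{rz''}{z'} .$$

*Step 1: elementary relations.* The hypotheses and Lemma 3 give $0<\theta\le\Theta\le1$. From $\delta D=\Theta\kappa-\theta Z$ we get
$$(\delta-\Theta)D=(\Theta-\theta)Z\ge0,\qquad(\delta-\theta)D=(\Theta-\theta)\kappa. \tag{10}$$
Equation (4) and the equation $Mz=0$ read
$$\kappa(\kappa-n+\Theta)=r^2,\qquad \chi=\frac n\theta+n-2\kappa. \tag{11}$$

At a fixed $r$, let $\Gamma(\sigma)=n/\sigma+n-2\kappa-2\sigma$. Since $Mk=0$, concavity of $1/k$ says that $\Gamma(\Theta)\ge0$. As $\Gamma$ is decreasing, $\Gamma\ge0$ on $(0,\Theta]$. In particular,
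$$\chi-2\theta=\Gamma(\theta)\ge0,\qquad \kappa+\theta\le\frac12\Big(\frac n\theta+n\Big)\le\frac n\theta. \tag{12}$$

By $\nu\ge1$, (10) and (11),
$$r^2Q_z\ge\kappa(\kappa-n+\Theta)-Z(Z-n+\theta)=D(\kappa+Z-n+\delta)\ge Z(D+\Theta-\theta)>0 .$$
Put $b=\hat z-z=S/Q_z$ and $B=rb$. Then $B\le2\theta D/(D+\Theta-\theta)$. With (10), this gives
$$0<B\le2\theta,\qquad B(\delta-\theta)\le\kappa(2\theta-B). \tag{13}$$
It remains to show that $Mb\le0$.

*Step 2: a formula for $Mb$.* Differentiating $Mz=0$ gives
$$M(z')=-\Big(2k'+\frac n{r^2}\Big)z'+\frac{2n}{r^3}z.$$
Use $Md=0$ and the product rule $M(vw)=vMw+wMv-nvw/r^2-2v'w'$ to obtain
$$\frac{r^2MS}S=-2(n-\Theta\kappa)-\frac{2n}\theta-2\delta\chi .$$
From $Q_z'=-S$ we get $b'=S'/Q_z+b^2$ and $b''=S''/Q_z+3bb'-b^3$. Therefore
$$Mb=\frac{MS}{Q_z}-3bb'+b^3+\Big(2k-\frac nr\Big)b^2 .$$
Substituting $rb'/b=B-\delta-\chi$ and $2\kappa-n=n/\theta-\chi$ yields
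$$-\frac{r^2Mb}b=2(n-\Theta\kappa)+\frac n\theta(2-B)+2(\chi-B)(\delta-B)-B\delta. \tag{14}$$

*Step 3: the sign.* By $\chi\ge B$, $\delta\ge\Theta$ and (13), the right side of (14) is at least
$$F(B):=2(n-\Theta\kappa)+\frac n\theta(2-B)+2(\chi-B)(\Theta-B)-B\theta-\kappa(2\theta-B).$$
Regard $F$ as a polynomial in $B$. For $B\le2\theta$, (12) gives
$$F'(B)=-\frac n\theta-2\chi-2\Theta+4B-\theta+\kappa\le\kappa+\theta-\frac n\theta\le0 .$$
Hence, using $\Theta-2\theta\ge-\theta$,
$$\tfrac12F(B)\ge\tfrac12F(2\theta)=\frac n\theta-\Theta\kappa-\theta^2+\Gamma(\theta)(\Theta-2\theta)\ge J(\theta),$$
where
$$J(\sigma)=\frac n\sigma-n-n\sigma+(2\sigma-\Theta)\kappa+\sigma^2 .$$
On $(0,\Theta]$ we have $J'(\sigma)=-n/\sigma^2-n+2\kappa+2\sigma\le-\Gamma(\sigma)\le0$. Therefore, by (11),
$$J(\theta)\ge J(\Theta)=n\Big(\frac1\Theta-1\Big)+\Theta(\kappa-n+\Theta)>0 .\qquad∎$$

**Proof of Proposition 7.** Put $f=u^p$, $x=x_f=px_u$ and $y=x_g$. Then $f$ is tame, $g\in\mathcal P$, and $Mx\ge0$.

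*Step 1: $V_g>0$ and $y<k$.* If $\nu=1$, then $g=G_1f$. If $p=1$, then $g=G_1G_\nu(V_uu)$. In both cases $V_g>0$ and Lemma 3(a) applies.

*Step 2: $y\le x$.* At a fixed $r$, the expression $Mx_u-2(k-\zeta)x_u'$ is affine in $\zeta$. It is nonnegative at $\zeta=x_u$ by (8), and at $\zeta=k$ because $Mx_u\ge0$. Where $x<y$ we have $x_u\le x<k$, and so
$$-V_f'=p\,[Mx_u-2(k-x)x_u']\ge0 .$$
Lemma 4(a) with $\tilde g=-f$ now shows that $f/g$ is nonincreasing. Thus $y\le x$, and $V_g=1-\nu+f/g$ is nonincreasing. It remains to prove $My\ge0$.

*Step 3: propagation of signs.* Let $z$ be a function with $Q_z>0$ and $z(r_0)=y(r_0)$. Put $h=y-z$ and $H=\log(Q_y/Q_z)$. Then
$$h'=\Big(y+z-\frac nr\Big)h+Q_z(e^H-1),\qquad H'=h+\hat z-x .$$
So $\tilde h=h\exp\big(-\int_{r_0}^r(y+z-n/r)\big)$ vanishes at $r_0$, and $\tilde h'$ has the sign of $H$. This has two consequences.

- **(L)** If $H<0$ just to the left of $r_0$, and $\hat z\ge x$ on $(0,r_0]$, then $h>0$ on $(0,r_0)$.
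- **(R±)** If $\pm H>0$ just to the right of $r_0$, and $\pm(\hat z-x)\ge0$ on $[r_0,r_1)$, then $\pm h>0$ and $\pm H>0$ on $(r_0,r_1)$.

Indeed, as long as $H$ keeps its sign, $h$ has the stated sign. The equation for $H'$ then shows that $|H|$ increases as we move away from $r_0$, so $H$ cannot vanish.

Since $y(0)=0$, the conclusion of (L) is impossible if $z$ is positive and nonincreasing on $(0,r_0]$.

*Step 4: $y/k$ is nondecreasing.* Suppose $(y/k)'(r_0)<0$. Take $z=ck$ with $c=y(r_0)/k(r_0)\in(0,1)$. Then $Q_z=\nu-c+c(1-c)k^2>0$ and $H(r_0)<0$.

For $N\ge2$, Lemma 8 shows that $\hat z/k$ is convex in $t$ and bounded at infinity, hence nonincreasing. For $N=1$ it is constant. Since $x/k$ is nondecreasing, either $\hat z\ge x$ on $(0,r_0]$ or $\hat z\le x$ on $[r_0,\infty)$.

The first case is excluded by (L). In the second, (R−) shows that $\tilde h$ is negative and decreasing on $(r_0,\infty)$. But $\tilde h$ is a constant multiple of $r^ngK^ch$, which tends to $0$. This is a contradiction.

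*Step 5: $My\ge0$.* Suppose $My(r_0)<0$. By (9) and Steps 1 and 2, $y'(r_0)<0$. For $N=1$ this contradicts Step 4, so let $N\ge2$.

Let $z$ solve $Mz=0$ with $z=y$ and $z'=y'$ at $r_0$. Then $z/k$ is affine in $t$, and it is nondecreasing by Step 4. In particular $z<k$ on $(0,r_0]$ and $z>0$ on $[r_0,\infty)$.

We also have $z'<0$, hence $z>0$, on $(0,r_0]$. Otherwise, at the last zero of $z'$ before $r_0$, the equation would give $z''=nz/r^2>0$, which is impossible.

Let $[r_0,r_1)$ be the maximal interval on which $z<k$ and $z'<0$. Lemma 8 applies on $(0,r_1)$, so $(\hat z-x)/k$ is convex in $t$ there. By (9), its value at $r_0$ is
$$\varepsilon=-\frac{My}{kQ_y}(r_0)>0 .$$
Thus $H(r_0)=0$ and $H'(r_0)>0$. By convexity, $\hat z-x\ge\varepsilon k$ holds on $(0,r_0]$ or on $[r_0,r_1)$.

The first case is excluded by (L). In the second, (R+) gives $z<y\le x$ on $(r_0,r_1)$. By Lemma 8,
$$\frac2r\ge-\frac{2z'}z\ge\hat z-z\ge\hat z-x\ge\varepsilon\qquad\text{on }(r_0,r_1).$$
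Hence $r_1<\infty$ and $z'(r_1)<0$. Also $z(r_1)\le y(r_1)<k(r_1)$. This contradicts the maximality of $r_1$. ∎

## 5. Uniqueness

Put $T_jv=G_{\mu_j}(v^{p_j})$ and $T=T_1\circ\dots\circ T_m$. System (2) reads $u_j=T_ju_{j+1}$. Each $T_j$ preserves $\mathcal P$ and $\preceq$. By Proposition 7 and the hypothesis on the masses, each $T_j$ also preserves $\mathcal C$. The map $T$ is homogeneous of degree $\Pi$.

**Proposition 9.** *If (2) has a solution, then it has a radial solution $(U_j)$ for which every $P_j=U_{j+1}^{p_j}/U_j$ is nonincreasing and nonconstant.*

*Proof.* Let $(u_j)$ be a solution, centered as in Lemma 6. Fix $0<a<1/\Pi$. By (5), (8) and $x_{E_a}'>0$, we have $E_a\in\mathcal C$.

For large $R$, Lemma 6 gives $E_a\preceq u_1$. Apply Lemma 5 $m$ times, losing a factor $\Pi^{-1/m}$ in the exponent each time. This gives $E_a\preceq TE_a$ for large $R$. Fix such an $R$.

Define $v_0=E_a/E_a(0)$ and $v_{i+1}=Tv_i/(Tv_i)(0)$. Then $v_i\in\mathcal C$ and
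$$v_0\preceq v_1\preceq v_2\preceq\dots\preceq u_1 .$$
So the $v_i$ decrease pointwise in $i$, are uniformly Lipschitz, and lie between $u_1/u_1(0)$ and $v_0$. They converge uniformly to a positive function $v$ with $Tv=cv$, where $c=(Tv)(0)>0$.

The function $U_1=c^{-1/(\Pi-1)}v$ is a fixed point of $T$, and $U_j=T_j\cdots T_mU_1$ solves (2). Each $P_j$ is a pointwise limit of quotients $w^{p_j}/T_jw$ with $w\in\mathcal C$. It is therefore nonincreasing by Proposition 7. It is nonconstant because $\Delta$ has no eigenfunction in $L^2(\mathbb R^N)$. ∎

Now let $(u_j)$ be any solution centered at the origin. Put $U_j^\lambda(r)=U_j(\lambda r)$. Then
$$\frac{(-\Delta+\mu_j)U_j^\lambda}{(U_{j+1}^\lambda)^{p_j}}=\lambda^2-\frac{(\lambda^2-1)\mu_j}{P_j(\lambda r)} . \tag{15}$$
For $\lambda\ne1$ this function of $r$ is nonconstant. It is nonincreasing if $\lambda>1$ and nondecreasing if $\lambda<1$.

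By Lemma 6, the quotient
$$\mathcal R_j(\lambda,r)=\frac{x_{U_j^\lambda}(r)}{x_{u_j}(r)}=\frac{\lambda\,x_{U_j}(\lambda r)}{x_{u_j}(r)}$$
extends continuously to $(0,\infty)\times[0,\infty]$, with $\mathcal R_j(\lambda,\infty)=\lambda$. Uniformly in $r$, it tends to $\infty$ as $\lambda\to\infty$ and to $0$ as $\lambda\to0$.

The set
$$I=\{\lambda>1:\ u_j\preceq U_j^\lambda\ \text{for all }j\}$$
is therefore nonempty and closed in $(1,\infty)$. We show that it is open. If $\lambda\in I$, then
$$u_j=T_ju_{j+1}\preceq g_j:=T_jU_{j+1}^\lambda .$$
By (15) and Lemma 4(b), $x_{g_j}<x_{U_j^\lambda}$ on $(0,\infty)$, and the same strict inequality holds for the derivatives at $0$. So $\mathcal R_j(\lambda,\cdot)>1$ on the compact interval $[0,\infty]$, and this persists for nearby $\lambda$.

Thus $I=(1,\infty)$. The same argument with reversed inequalities applies on $(0,1)$. We have proved
$$u_j\preceq U_j^\lambda\quad(\lambda>1),\qquad U_j^\lambda\preceq u_j\quad(\lambda<1). \tag{16}$$
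Letting $\lambda\to1$ gives $u_j=b_jU_j$ with constants $b_j>0$. The equations force $b_j=b_{j+1}^{p_j}$, so $b_j=b_j^\Pi$ and $b_j=1$. This proves uniqueness in Theorem 2.

## 6. Nondegeneracy

Let $\varphi$ solve (3) at $U=(U_j)$. By (6), $(c_je^{-ar})$ is a supersolution for $r\ge\rho$. So (MP) and interior estimates give
$$|\varphi_j|+|\nabla\varphi_j|\le C_ae^{-ar}\qquad\text{for every }a<1. \tag{17}$$
We treat each spherical harmonic component separately. For $N=1$ these are the even part ($l=0$) and the odd part ($l=1$).

### The radial component

Let $\varphi$ be radial, and put
$$\phi_j=\frac{\varphi_j}{U_j},\qquad X_j=-\frac{rU_j'}{U_j},\qquad \Psi_j=p_jX_{j+1}-2+\frac{2\mu_j}{P_j}.$$
Direct computation gives
$$\frac{(-\Delta+\mu_j)(-rU_j')}{U_{j+1}^{p_j}}=\Psi_j,\qquad\frac{(-\Delta+\mu_j)\varphi_j}{U_{j+1}^{p_j}}=p_j\phi_{j+1}. \tag{18}$$
By (16) with $u=U$, every $X_j$ is nondecreasing. Hence every $\Psi_j$ is nondecreasing and nonconstant. By Lemma 4(b), every $X_j$ has positive derivative on $(0,\infty)$ and positive second derivative at $0$. The same then holds for every $\Psi_j$.

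By (7) and Lemma 6, $(\log(1/P_m))'\to p_m-1>0$. So $\Psi_m'$ grows exponentially. By (17) and Lemma 6, $\phi_1'=O(e^{\varepsilon r})$ for every $\varepsilon>0$. The quotient $p_m|\phi_1'|/\Psi_m'$ is therefore continuous on $[0,\infty)$ and tends to $0$ at infinity. Let $\tau$ be its maximum.

Suppose $\tau>0$. Both functions $\tau\Psi_m\pm p_m\phi_1$ are nondecreasing and nonconstant. By (18) and Lemma 4(b), the functions $\tau X_m\pm\phi_m$ are strictly increasing. Hence so are $\tau\Psi_{m-1}\pm p_{m-1}\phi_m$. Continuing down to the index $1$ gives
$$|\phi_1'|<\tau X_1'\ \text{ on }(0,\infty),\qquad|\phi_1''(0)|<\tau X_1''(0).$$
Since $p_mX_1'\le\Psi_m'$, the maximum $\tau$ is not attained. This is a contradiction.

So $\phi_1$ is constant. By (18), all the $\phi_j$ are constant and $\phi_j=p_j\phi_{j+1}$. Since $\Pi>1$, they vanish.

### Components of degree $l\ge1$

The radial coefficients, still denoted by $\varphi_j$, are $O(r^l)$ at $0$. They solve (3) with the extra potential $\Lambda_l/r^2$, where $\Lambda_l=l(l+N-2)\ge n$. The functions $v_j=-U_j'>0$ solve this system for $l=1$, and $v_j'(0)>0$.

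Suppose $\varphi\not\equiv0$. By ODE uniqueness, after a change of sign we have
$$\tau:=\max_j\sup_{0<r\le\rho}\frac{\varphi_j}{v_j}\in(0,\infty).$$
The functions $w_j=\tau v_j-\varphi_j$ satisfy
$$\Big(-\Delta+\mu_j+\frac{\Lambda_l}{r^2}\Big)w_j=A_jw_{j+1}+\tau\frac{\Lambda_l-n}{r^2}v_j. \tag{19}$$
They are nonnegative on $(0,\rho]$, and hence everywhere by (MP).

For some $j$, either $w_j$ vanishes at a point of $(0,\rho]$, or $w_j'(0)=0$. In the first case $w_j\equiv0$ by the strong maximum principle. The second case requires $l=1$. There Hopf's lemma, applied to $w_j(r)\xi_1/r$ on $\{\xi_1>0\}$, again gives $w_j\equiv0$.

Now (19) forces $l=1$ and $w_{j+1}\equiv0$. Going around the cycle gives $\varphi=\tau v$. So only the translation modes occur, and Theorem 2 is proved. ∎

## 7. Proof of Theorem 1

Order the masses so that $\mu_m$ is the smallest. The operator $L^{-1}=G_{\mu_1}\cdots G_{\mu_m}$ has a strictly positive kernel.

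*Existence.* The form $\langle Lu,u\rangle$ is equivalent to the squared $H^m$ norm, and $p$ is subcritical. So the quotient in part 3 has a minimizer $u$, by the standard concentration-compactness argument [13]. The function $f=|u|^{p-1}u$ then maximizes the dual quotient $\langle f,L^{-1}f\rangle/\|f\|_{(p+1)/p}^2$. Comparing $f$ with $|f|$ shows that $f$ has constant sign. Thus every minimizer is a multiple of a positive solution of $Lu=u^p$.

*Uniqueness.* Let $u\in H^m$ be any positive solution. Then $u=L^{-1}u^p$. The usual subcritical bootstrap shows that $u$ is bounded, smooth and tends to $0$. Put $u_m=G_{\mu_m}u^p$ and $u_j=G_{\mu_j}u_{j+1}$ for $j<m$. Then $u_1=u$, and $(u_j)$ solves (2) with
$$p_1=\dots=p_{m-1}=1,\qquad p_m=p.$$
The hypotheses of Theorem 2 hold. This proves parts 1 and 3.

*The linearization.* Suppose $\varphi\in H^m$ and $L\varphi=pU^{p-1}\varphi$. By the same bootstrap, $\varphi_m=G_{\mu_m}(pU^{p-1}\varphi)$ and $\varphi_j=G_{\mu_j}\varphi_{j+1}$ ($j<m$) solve (3), with $\varphi_1=\varphi$. Hence $\varphi=e\cdot\nabla U$. Conversely, each $\partial_iU$ lies in the kernel.

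Finally, the quadratic form of $L-pU^{p-1}$ is negative at $U$. It is nonnegative on $\{\varphi:\int U^p\varphi=0\}$ because $U$ is a minimizer. So the Morse index is one. ∎

## References

1. C. J. Amick, J. F. Toland, *Homoclinic orbits in the dynamic phase-space analogy of an elastic strut*, European J. Appl. Math. 3 (1992).
2. M.-F. Bidaut-Véron, H. Giacomini, *A new dynamical approach of Emden–Fowler equations and systems*, Adv. Differential Equations 15 (2010).
3. D. Bonheure, J.-B. Casteras, E. Moreira dos Santos, R. Nascimento, *Orbitally stable standing waves of a mixed dispersion nonlinear Schrödinger equation*, SIAM J. Math. Anal. 50 (2018); arXiv:1710.09775.
4. D. Bonheure, R. Nascimento, *Waveguide solutions for a nonlinear Schrödinger equation with mixed dispersion*, in Contributions to Nonlinear Elliptic Equations and Systems, Birkhäuser, 2015.
5. B. Buffoni, A. R. Champneys, J. F. Toland, *Bifurcation and coalescence of a plethora of homoclinic orbits for a Hamiltonian system*, J. Dynam. Differential Equations 8 (1996).
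6. J. Busca, B. Sirakov, *Symmetry results for semilinear elliptic systems in the whole space*, J. Differential Equations 163 (2000).
7. W. Choi, Y. Hong, J. Seok, *Uniqueness and symmetry of ground states for higher-order equations*, Calc. Var. Partial Differential Equations 57 (2018).
8. R. Dalmasso, *Existence and uniqueness of positive solutions of semilinear elliptic systems*, Nonlinear Anal. 39 (2000).
9. Q. Guo, *Existence, relative Morse index and the number of positive multi-peak solutions to subcritical Hamiltonian systems*, arXiv:2611.14899.
10. S. Karlin, *Total Positivity*, Stanford University Press, 1968.
11. M. K. Kwong, *Uniqueness of positive solutions of $\Delta u-u+u^p=0$ in $\mathbb R^n$*, Arch. Rational Mech. Anal. 105 (1989).
12. E. Lenzmann, T. Weth, *Symmetry breaking for ground states of biharmonic NLS via Fourier extension estimates*, J. Anal. Math. 152 (2024).
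13. P.-L. Lions, *The concentration-compactness principle in the calculus of variations. The locally compact case*, Ann. Inst. H. Poincaré Anal. Non Linéaire 1 (1984).
14. L. Maia, G. Nornberg, F. Pacella, *Existence, nonexistence and uniqueness for Lane–Emden type fully nonlinear systems*, arXiv:2107.05536.
15. M. I. Weinstein, *Modulational stability of ground states of nonlinear Schrödinger equations*, SIAM J. Math. Anal. 16 (1985).
16. J. Xia, C. Zhang, X. Zhang, *Positive solutions to the nonlinear Choquard equation: symmetry, uniqueness, and nondegeneracy*, arXiv:2611.05138.
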